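\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks,bookmarksnumbered=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\Chat}{\widehat{\C}}
\newcommand{\Mcal}{\mathcal M}
\newcommand{\Xcal}{\mathcal X}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Cent}{\operatorname{Cent}_{\mathrm{an}}}
\newcommand{\iter}[2]{#1^{\circ #2}}
\newcommand{\cyc}[1]{\langle #1\rangle}

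\title{Analytic centralisers of maps of finite type\\
and the Brjuno dichotomy in every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a rational map, or a meromorphic function with finitely many
singular values. We prove that at a nonlinearizable indifferent periodic
point, the iterates of the return map have finite index in its local
analytic centraliser. The index is at most the number of singular orbits
accumulating at the point. At a fixed point of a rational map of degree $d$
we describe the centraliser completely and obtain the optimal bound $d$ for
the index. For polynomials the optimal bound is $d-1$, and every local
symmetry is a polynomial or the inverse of one. The case $d=2$ is a recent
theorem of Si. We also show that every nonlinearizable diffeomorphism in
the Arnold family has trivial centraliser, and that the centraliser of a
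nonlinearizable entire germ is countable, whatever its singular set.
The proof attaches to each finite family of symmetries a Riemann surface of
genus at most one. A monodromy argument produces a subsurface of genus two
unless the symmetries carry singular orbits to singular orbits.
\end{abstract}

\tableofcontents

\section{Introduction and main results}\label{sec:intro}

\subsection{Local analytic symmetries}
Let $F$ be an invertible holomorphic germ fixing a point $z_0$. We denote by
$\Cent(F,z_0)$, or by $\Cent(F)$ if $z_0=0$, the group of invertible
holomorphic germs that fix $z_0$ and commute with $F$. It contains
$\cyc F=\{\iter Fk:k\in\Z\}$, and it is called \emph{trivial} if it
contains nothing else. A linearizable germ has an uncountable centraliser,
and by a construction of P\'erez Marco~\cite{PM} so do some
nonlinearizable ones. In contrast, Si~\cite{Si} recently proved that
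$e^{2\pi i\alpha}z+z^2$, with $\alpha$ irrational, has trivial centraliser
whenever it is not linearizable. We show that this rigidity is governed by
the singular values, and that it requires the map to be neither quadratic
nor algebraic.

Let $\Mcal$ be the class of nonconstant holomorphic maps
$f:\Chat\setminus E(f)\to\Chat$, where $E(f)$ is a compact countable set,
possibly empty, over no point of which $f$ extends holomorphically. This
class contains the nonconstant meromorphic functions on $\C$ and on
$\C^*$, and it is closed under composition~\cite{Bolsch,OS}. A map
$f\in\Mcal$ has \emph{finite type} if it is a covering over the complement
of a finite set. The smallest such set is the set $S(f)$ of \emph{singular
values}. Every rational map has finite type.

Given a compact set $K$, call $v\in S(f)$ \emph{active at $K$} if its
forward orbit is defined for all time and the part of this orbit outside
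$K$ has an accumulation point in $K$. Call two singular values
\emph{equivalent} if their forward orbits meet. Let $\nu(f,K)$ be the
number of equivalence classes of singular values that are active at $K$.

\begin{theorem}[Centraliser rigidity in finite type]\label{thm:main}
Let $f\in\Mcal$ have finite type and not be a M\"obius map. Let $z_0$ be an
indifferent periodic point of exact period $p$ at which $\iter fp$ is not
analytically linearizable. Then
\begin{equation}\label{eq:main}
 \bigl[\Cent(\iter fp,z_0):\cyc{\iter fp}\bigr]\le\nu(f,\{z_0\}).
\end{equation}
\end{theorem}

The hypothesis covers all Cremer points and all parabolic points. In
particular the centraliser is trivial at every such periodic point of
$z^d+c$ or of $\lambda e^z$. For rational maps we determine the group.

\begin{theorem}[Structure and optimal index]\label{thm:rational}
Let $f$ be a rational map of degree $d\ge2$ with a nonlinearizable
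indifferent fixed point at $0$. There exist integers $m,n\ge1$, an $n$th
root of unity $\omega$, and rational maps $\varphi$ and $g(w)=wR(w^n)$, with
$R$ rational and with $\varphi$ and $g$ locally invertible at their common
fixed point $0$, such that
$f\circ\varphi=\varphi\circ(\omega\,\iter gm)$ and
\begin{equation}\label{eq:structure}
 \Cent(f)=\{\varphi\circ(\zeta\,\iter gk)\circ\varphi^{-1}:
 \zeta^n=1,\ k\in\Z\}\simeq\Z/n\Z\times\Z .
\end{equation}
Moreover,
\begin{equation*}
 [\Cent(f):\cyc f]=nm\le d .
\end{equation*}
If $f$ is a polynomial, one can take $\varphi=\id$ and $g$ a polynomial, and
then $nm\le d-1$. Both bounds are attained in every degree.
\end{theorem}

Let $\Bcal$ be the set of irrational $\alpha$ whose continued-fraction
denominators satisfy $\sum q_j^{-1}\log q_{j+1}<\infty$. A recent preprint
of Dudko--Luo--Zhang~\cite[Theorem~I]{DLZ}, which builds on work of
Buff--Ch\'eritat--Roesch, extends the quadratic theorem of
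Yoccoz~\cite{Yoccoz}: \emph{a polynomial of degree at least two is
linearizable at a fixed point of multiplier $e^{2\pi i\alpha}$, $\alpha$
irrational, if and only if $\alpha\in\Bcal$.} We use this result only in
the next statement.

\begin{corollary}[The Brjuno dichotomy in every degree]\label{cor:dichotomy}
Let $f(z)=e^{2\pi i\alpha}z+\cdots$ be a polynomial of degree $d\ge2$, with
$\alpha$ irrational. If $\alpha\in\Bcal$, then $\Cent(f)$ is conjugate to
the group of dilations. If $\alpha\notin\Bcal$, then $\Cent(f)$ is generated
by one polynomial and a finite group of rotations, and $\cyc f$ has index
at most $d-1$ in it. The centraliser is trivial if and only if
$\alpha\notin\Bcal$, no nontrivial rotation about $0$ commutes with $f$,
and $f$ is not a second or higher iterate of a polynomial fixing $0$.
\end{corollary}

The method also applies along the circle $\T=\{|z|=1\}$. There $\Cent(f,\T)$
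denotes the group of orientation-preserving analytic diffeomorphisms of
$\T$ commuting with $f$, and \emph{linearizable} means analytically
conjugate to a rotation.

\begin{theorem}[Circle diffeomorphisms]\label{thm:circle}
Let $f\in\Mcal$ have finite type and not be a M\"obius map. If $f$ restricts
to a nonlinearizable orientation-preserving analytic diffeomorphism of
$\T$, then $[\Cent(f,\T):\cyc f]\le\nu(f,\T)$. Furthermore, for all
$a\in\R$ and $0<b<1/(2\pi)$, the Arnold map $x\mapsto x+a+b\sin2\pi x$ of
$\R/\Z$ has trivial analytic centraliser if and only if it is not
linearizable.
\end{theorem}

Our last result makes no assumption on singular values.

\begin{theorem}[Entire germs]\label{thm:entire}
If an entire function $f$ has a nonlinearizable indifferent fixed point at
$0$, then $\Cent(f)$ is countable.
\end{theorem}

Thus none of the examples of~\cite{PM} with uncountably many symmetries is
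analytically conjugate to the germ of an entire function.

\subsection{Relation to previous work}
The closest earlier result is that of Si~\cite{Si}, which is
Theorem~\ref{thm:main} for an irrationally indifferent fixed point of a
quadratic polynomial. Before it, Avila--Cheraghi--Eliad~\cite{ACE} had
treated the rational parameters and a dense set of irrational parameters
in that family. For each $b$ they also found Arnold maps with trivial
centraliser, having a dense set of irrational rotation numbers.
Theorem~\ref{thm:circle} settles all parameters. At parabolic points, the
link between symmetries and singular values through horn maps is well
known, and it is the mechanism of~\cite{ACE}. The main content of
Theorem~\ref{thm:main} is therefore the Cremer case, although our proof
does not distinguish the two.

We take two ideas from~\cite{Si}. One is to apply Inou's globalization of a
local conjugacy~\cite{Inou} at a neutral point. The other is to let
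nonlinearizability exclude a hyperbolic surface by Schwarz's lemma. The
rest of Si's proof uses the degree two, and it makes the surface algebraic,
a step for which we have no transcendental analogue. We replace it by the
monodromy argument of Section~\ref{sec:monodromy}, which needs only a bound
on the genus.

The use of the genus of fibre products to restrict functional equations
goes back to Ritt and is central to the work of Pakovich. He proved that
the \emph{rational} maps commuting with a non-special rational map form a
finite group modulo its iterates~\cite{Pakovich}. For polynomials,
invariant algebraic curves were classified by Medvedev--Scanlon~\cite{MS}.
These results are close to Theorem~\ref{thm:rational} once the symmetries
are known to be algebraic, but we do not use them. In the algebraicity
statement, Proposition~\ref{prop:sphere}, Eremenko's theorem on
transcendental semiconjugacies~\cite{Eremenko} could be invoked as
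in~\cite{Inou,JX}. We give a short direct argument instead.

\subsection{Outline of the proofs}
There are four steps.

\textbf{Step 1 (globalization).}
For a finite family $H$ of symmetries, we continue the curve
$z\mapsto(h(z))_{h\in H}$ analytically. This gives a Riemann surface $X_H$
with coordinates $\phi_h$ and a map $G$, defined off a closed countable
set, such that $\phi_h\circ G=f\circ\phi_h$.

\textbf{Step 2 (genus).}
If $X_H$ had genus at least two, the iterates of $G$ would extend over
their singularities and be equicontinuous at the fixed point. Hence the
genus is at most one.

\textbf{Step 3 (monodromy).}
Suppose that a singular value of $G$ is sent by some $\phi_h$ to a point
that is regular for a high iterate of $f$. Two monodromy groups then
commute, and the surface of a larger family has genus at least two. So all
the $\phi_h$ send singular values of $G$ into a fixed finite part of the
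postsingular set of $f$.

\textbf{Step 4 (counting).}
The orbits of these singular values accumulate at the fixed point. This
assigns an active singular orbit to each $h\in H$. By the identity theorem,
two symmetries with the same orbit differ by an iterate.

\subsection{Organization}
Section~\ref{sec:surface} constructs the surface, and
Section~\ref{sec:genus} bounds its genus and identifies it for rational
maps. Section~\ref{sec:monodromy} contains the monodromy argument.
Section~\ref{sec:conclude} proves the results stated above, gives examples,
and records what remains open.

\section{Analytic branches and the surface of a commuting family}
\label{sec:surface}

\subsection{Instability of the iterates}
We treat fixed points and circles together. In
Sections~\ref{sec:surface}--\ref{sec:monodromy}, $f\in\Mcal$ is not a
M\"obius map, and one of the following holds:
\begin{itemize}
\item $K=\{0\}$, $f(0)=0$ and $|f'(0)|=1$;
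\item $K=\T$, and $f|_\T$ is an orientation-preserving analytic
diffeomorphism.
\end{itemize}
In both cases \emph{$f$ is assumed not to be linearizable}. Elements of the
centraliser, including the negative iterates of $f$, are regarded as germs
along $K$. A \emph{round neighbourhood} of $K$ is a disc $|z|<r$ in the
first case and an annulus $|\log|z||<r$ in the second. We put
$\tau(z)=1/\bar z$.

The set $E_n=E(\iter fn)$ consists of the points where the $n$-fold
composition is undefined. If $f$ has finite type, then $\iter fn$ is a
covering over the complement of the finite set
\begin{equation*}
 S_n=\bigcup_{0\le j<n}\iter fj\bigl(S(f)\setminus E_j\bigr),
 \qquad E_0=\varnothing .
\end{equation*}
Its inverse branches therefore continue along all paths avoiding $S_n$.

\begin{lemma}[Removable punctures]\label{lem:removable}
Let $F\in\Mcal$ have finite type, let $\chi:\D\to\Chat$ be holomorphic and
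nonconstant, and let $\psi:\D^*\to\Chat\setminus E(F)$ be holomorphic with
$F\circ\psi=\chi$. Then $\psi$ extends holomorphically to $0$, and
$\psi(0)\notin E(F)$.
\end{lemma}
\begin{proof}
Take a small punctured disc $\Delta^*$ about $\chi(0)$ free of singular
values. Near $0$, the map $\psi$ takes values in one component $T$ of
$F^{-1}(\Delta^*)$. Since $\chi$ sends a small circle to an essential loop
in $\Delta^*$, the covering $T\to\Delta^*$ is finite. So there is a
conformal isomorphism $\theta:\D^*\to T$ with $F(\theta(t))=t^k$ in a
coordinate on $\Delta^*$. Being injective, $\theta$ extends to a univalent
map on $\D$. Then $F$ extends over $\theta(0)$, so $\theta(0)\notin E(F)$.
Finally, $\theta^{-1}\circ\psi$ tends to $0$ at $0$.
\end{proof}

\begin{lemma}[Instability]\label{lem:unstable}
Let $U$ and $U'$ be round neighbourhoods of $K$.
\begin{enumerate}
\item[\rm(a)] The germs $\iter fn$, $n\ge0$, do not all extend to
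holomorphic maps $U'\to U$. The same is true of the germs $\iter f{-n}$.
\item[\rm(b)] If $f$ has finite type, it is impossible that every germ
$\iter f{-n}$ continues to a single-valued inverse branch of $\iter fn$ on
the complement in $U$ of a finite set depending on $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Suppose that the forward iterates extend. If $K=\{0\}$, any limit of the
averages $M^{-1}\sum_{n<M}f'(0)^{-n}\iter fn$ linearizes $f$.

If $K=\T$, let $F$ be a lift of $f$ to $\R$, with rotation number $\rho$.
The functions $\iter Fn-\id$ have uniformly bounded imaginary parts on a
strip, so the functions $\iter Fn-\iter Fn(0)$ are locally uniformly
bounded there. A limit $\psi$ of their averages satisfies
$\psi(x+1)=\psi(x)+1$ and $\psi\circ F=\psi+\rho$. It is analytic and
nondecreasing on $\R$, hence strictly increasing. If $\psi'$ had real
zeros, they would project to a finite $f$-invariant set, and $\rho$ would be
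rational. Since $\psi$ is injective, $f|_\T$ would have finite order. The
derivatives $(\iter Fn)'$ would then have a positive lower bound, and so
would $\psi'$, which is absurd. Thus $\psi$ linearizes $f$. The same proofs
apply to the germ $f^{-1}$.

(b) Otherwise Lemma~\ref{lem:removable} gives maps
$g_n:U\to\Chat\setminus E_n$ with $\iter fn\circ g_n=\id$, which are
therefore univalent. After shrinking $U$, they all omit a point
$c\notin K$. Indeed, if $E(f)\ne\varnothing$ we take $c\in E(f)$.
Otherwise $f$ is rational of degree at least two. It has infinitely many
periodic points, of which only finitely many lie on $K$, and we take $c$ in
a cycle disjoint from $U$. If $K=\T$, the maps $g_n$ also omit $\tau(c)$, by
symmetry. After a M\"obius conjugacy preserving $K$, we may assume that they
omit $\infty$, and also $0$ when $K=\T$. The derivatives $g_n'$ are
uniformly bounded on $K$. This is clear for $K=\{0\}$ and follows from
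Koebe's one-quarter theorem for $K=\T$. Koebe's growth theorem now makes
$(g_n)$ equicontinuous at $K$, contrary to (a).
\end{proof}

\subsection{Globalization on a surface of branches}
Let $H$ be a finite index set. Denote by $\Xcal_H$ the set of germs of
injective holomorphic maps $(\C,0)\to\Chat^H$, modulo biholomorphic changes
of parameter. An injective representative $\gamma$ on a disc defines a
chart, which sends $t$ to the germ of $\gamma$ at $t$. Let
$\pi=(\phi_h)_{h\in H}:\Xcal_H\to\Chat^H$ be evaluation at the centre.
This is the classical construction of an analytic configuration. For two
coordinates, the next lemma is contained in~\cite[Section~2]{Si}.

\begin{lemma}[Lifting to the branches]\label{lem:lift}
Each component of $\Xcal_H$ is a Riemann surface, and $\pi$ is holomorphic
and locally injective. Every locally nonconstant holomorphic map $\Psi$
from a Riemann surface to $\Chat^H$ has a unique holomorphic lift to
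$\Xcal_H$. The same holds for an arbitrary index set if $\Chat$ is replaced
by $\C$ and the coordinates of a germ are required to have a common domain.
\end{lemma}
\begin{proof}
Near a given point choose a parameter $t$ in which one nonconstant
coordinate of $\Psi$ reads $t^m$. Let $\ell$ be the greatest common divisor
of all exponents occurring in the Taylor series of the coordinates. Then
$\Psi=\gamma(t^\ell)$, and finitely many coordinates of $\gamma$ already
have coprime exponents. These make $\gamma$ injective near $0$: an equality
$\gamma(s)=\gamma(s')$ forces $s'=\zeta s$ with $\zeta^{m/\ell}=1$, and for
$\zeta\ne1$ the solution $s=0$ of $\gamma(\zeta s)=\gamma(s)$ is isolated.
In the chart of $\gamma$, the lift is $t\mapsto t^\ell$. It is unique because
at a point where $\Psi$ is an immersion its value must be the germ of
$\Psi$.

The charts are compatible by the definition of $\Xcal_H$. Two irreducible
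curve germs that meet in a sequence tending to their centre coincide, which
gives the Hausdorff property. For infinite $H$, apply this to finitely many
coordinates on which both germs are injective, and apply the identity
theorem to the others.
\end{proof}

Now let $H$ be a nonempty finite family in the centraliser. On a small round
neighbourhood $U_0$ of $K$, the map $z\mapsto(h(z))_{h\in H}$ lifts to an
open embedding $\iota:U_0\to\Xcal_H$. Let $X_H$ be the component containing
its image. The set $\bigcup_h\phi_h^{-1}(E(f))$ is closed and countable in
$X_H$, so its complement is connected. On this complement let $G$ be the
lift of $(f\circ\phi_h)_{h\in H}$. Uniqueness of lifts gives
\begin{equation}\label{eq:diagram}
 \phi_h\circ\iota=h,\qquad \phi_h\circ G=f\circ\phi_h,\qquad
 G\circ\iota=\iota\circ f\ \text{ near }K .
\end{equation}
By the last identity, $G$ takes its values in $X_H$.

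\section{Uniformization: the surface has genus at most one}\label{sec:genus}

\subsection{The genus bound}
The genus of an open surface is the supremum of the genera of its compact
subsurfaces. We use two classical theorems. By Bochner~\cite{Bochner}, every
Riemann surface embeds in a \emph{maximal} one, that is, one which is not a
proper open subset of a connected Riemann surface. By the Picard theorem
for Riemann surfaces~\cite{Royden}, a holomorphic map from $\D^*$ to a
hyperbolic Riemann surface $Y$ extends to $\D$, with values in $Y$ or in a
Riemann surface containing $Y$.

\begin{proposition}\label{prop:genus}
For every nonempty finite family $H$ in the centraliser, $X_H$ has genus at
most one.
\end{proposition}
\begin{proof}
Suppose not, and embed $X_H$ in a maximal surface $\widehat X$. Its genus is
at least two, so it is hyperbolic. By maximality, holomorphic maps to
$\widehat X$ have only removable isolated singularities. Closed countable
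sets are then removable as well. Indeed, the points over which such a map
does not extend form a closed countable set without isolated points, and
this is empty by Baire's theorem.

The map $\iter Gn\circ\iota$ is holomorphic on
$U_0\setminus\bigcup_hh^{-1}(E_n)$. It therefore extends to a holomorphic map
$U_0\to\widehat X$, which sends $K$ into $\iota(K)$. By the Schwarz--Pick
lemma these maps do not increase hyperbolic distances. So they all send one
round neighbourhood $U'$ into $\iota(U_0)$. By \eqref{eq:diagram}, the maps
$\iota^{-1}\circ\iter Gn\circ\iota:U'\to U_0$ extend the germs $\iter fn$.
This contradicts Lemma~\ref{lem:unstable}(a).
\end{proof}

\subsection{The surface of a rational map}

\begin{proposition}\label{prop:sphere}
Let $f$ be rational and $K=\{0\}$. Then $X_H\simeq\Chat$, and the rational
functions $\phi_h$ generate its function field.
\end{proposition}
\begin{proof}
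Here $G$ is defined on all of $X=X_H$, and its germ at $\iota(0)$ is
conjugate to $f$. The Schwarz--Pick argument above shows that $X$ is not
hyperbolic. It is not a torus, since $G$ would be affine and hence
linearizable. It remains to exclude $\C$ and $\C^*$.

Suppose that $X$ is one of these. A preimage under $G$ of a generic point is
determined by a choice of one inverse branch of $f$ for each coordinate.
Since $G$ is open, all its fibres have at most $(\deg f)^{\#H}$ points. By
Picard's theorem $G$ is rational, and the punctures of $X$ form a totally
invariant set. If $\deg G=1$, then $G$ has the form $aw+b$ or $a/w$ and is
linearizable at $\iota(0)$. So $\deg G\ge2$, and near each puncture there is
a B\"ottcher coordinate in which $\iter G2(t)=t^q$, with $q\ge4$.

Suppose that some $\phi_h$ has an essential singularity at this puncture.
The backward orbit of $0$ under $f$ is infinite, because $0$ is not
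superattracting. Picard's theorem gives $k\ge0$ and a small $t\ne0$ at which
$\psi=\iter fk\circ\phi_h$ vanishes. Put $z_n=\psi(te^{2\pi i/q^n})$. For
large $n$,
\begin{equation*}
 0<|z_n|\le Cq^{-n},\qquad
 \iter f{2n}(z_n)=\psi(t^{q^n})=\iter f{2n}(\psi(t))=0 .
\end{equation*}
But $0<|f(z)|\le\frac32|z|$ for small $z\ne0$, and
$(3/2)^{2n}q^{-n}\to0$. Hence $\iter f{2n}(z_n)\ne0$ for large $n$, a
contradiction. Thus $\pi$ extends holomorphically over the punctures. Its
lift is a holomorphic map $\Chat\to X$ that is the identity on $X$, which
is impossible for noncompact $X$.

So $X\simeq\Chat$. Distinct points of $X$ are distinct branches of the
algebraic curve $\pi(X)$. Hence $\pi$ is generically injective, which is the
last assertion.
\end{proof}

\section{Monodromy rigidity of the singular orbits}\label{sec:monodromy}

In this section $f$ has finite type, $H$ is a finite subset of the
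centraliser containing $\id$, and $X=X_H$. The sets
\begin{equation*}
 \Sigma_n=\bigcup_{h\in H}\phi_h^{-1}(S_n)
\end{equation*}
are closed and discrete in $X$. Along $\iota(K)$ we have the tuple of germs
\begin{equation*}
 u=(f^{-1}\circ\phi_h)_{h\in H}.
\end{equation*}
It continues along every path in $X\setminus\Sigma_1$, and we call its
continuations \emph{determinations}. They describe inverse branches of
$G$. Let $\Sigma$ be the set of points of $\Sigma_1\setminus\iota(K)$ around
which some determination of $u$ is not single-valued.

\subsection{Many sheets over a small disc}

\begin{lemma}\label{lem:sheets}
For every round neighbourhood $U$ of $K$, there exist $N\ge1$ and a Jordan
domain $D$, with $\overline D\subset U\setminus K$, having the following
property. Some continuation of the germ $\iter f{-N}$, along a path in
$U\setminus S_N$ ending in $D$, has at least five determinations under
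continuation inside $D\setminus S_N$.
\end{lemma}
\begin{proof}
Delete from $U\setminus K$ either the positive or the negative real axis.
The resulting components, two or four in all, are simply connected sectors
covering $U\setminus K$. For a sector $\Omega$, let $m_N(\Omega)$ be the
number of determinations obtained by continuing $\iter f{-N}$ inside
$\Omega\setminus S_N$, starting from the part of $\Omega$ near $K$.
Postcomposition with $f$ maps the determinations of $\iter f{-N-1}$ onto
those of $\iter f{-N}$. So $m_N(\Omega)$ is nondecreasing in $N$.

Suppose that these sequences are bounded. Then there is $N_0$ beyond which
all the surjections are bijections. Let $U'\subset U$ be a round
neighbourhood on which $\iter f{-N_0}$ is a holomorphic inverse branch.
Every $\iter f{-N}$ is then single-valued on each set
$(\Omega\cap U')\setminus S_N$. These functions agree on overlaps, because
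every component of an overlap reaches $K$. This contradicts
Lemma~\ref{lem:unstable}(b).

Hence $m_N(\Omega)\ge5$ for some $\Omega$ and $N$. Five determinations are
joined by finitely many loops, which lie in a Jordan domain $D$ with
$\overline D\subset\Omega$.
\end{proof}

\subsection{Commuting monodromies create genus}
The next proposition is the central step.

\begin{proposition}[Common singular values]\label{prop:common}
There exists $N$ such that $\phi_h(\Sigma)\subset S_N$ for every $h\in H$.
\end{proposition}
\begin{proof}
Choose a round neighbourhood $U$ so small that each $\iota\circ h^{-1}$,
$h\in H$, is injective on $U$ and maps $U\setminus K$ into
$X\setminus\Sigma_1$. Take $N$ and $D$ from Lemma~\ref{lem:sheets}. Suppose
that $a\in\Sigma$ and $h_0\in H$ satisfy $\phi_{h_0}(a)\notin S_N$. Put
\begin{equation*}
 X^\circ=X\setminus\Sigma_N,\qquad
 v=\iter f{-N}\circ\phi_{h_0},\qquad W=\iota(h_0^{-1}(D)),
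\end{equation*}
where $v$ is a germ along $\iota(K)$. We may assume that $\partial W$ is
smooth and avoids $\Sigma_N$. Since $\overline W$ avoids $\Sigma_1$, there
is a coordinate disc $\Delta$ about $a$ whose closure is disjoint from
$\overline W$ and meets $\Sigma_N$ only at $a$. The two discs play opposite
roles:
\begin{enumerate}
\item[(i)] in $W\cap X^\circ$, every determination of $u$ is single-valued,
while some determination of $v$ has at least five continuations;
\item[(ii)] in $\Delta\setminus\{a\}$, every determination of $v$ is
single-valued, while some determination of $u$ is not.
\end{enumerate}
Fix a base point in $X^\circ$ close to $\iota(K)$, and let
$\Pi=\pi_1(X^\circ)$. Let $F_1$, $F_2$ and $F\subset F_1\times F_2$ be the
monodromy orbits of $u$, of $v$ and of the pair $(u,v)$. Let
$P:Z\to X^\circ$ be the connected covering with fibre $F$. We obtain two
incompatible estimates for the genus of $Z$.

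\emph{The upper bound.}
Let $H'$ be the family consisting of the germs $f^{-1}\circ h$, $h\in H$,
and $\iter f{-N}\circ h_0$. It lies in the centraliser. On $Z$, the pair
$(u,v)$ is a single-valued holomorphic map to $\Chat^{H'}$, and it lifts to
$\Theta:Z\to X_{H'}$. Apply $f$ to the coordinates indexed by the germs
$f^{-1}\circ h$, and forget the last coordinate. The lift of this map is a
holomorphic map $\rho$ from a neighbourhood of $\Theta(Z)$ to $X$, with
$\rho\circ\Theta=P$.

If $\Theta(z)=\Theta(z')$, then $P(z)=P(z')$. Let $s$ and $s'$ be the local
sections of $P$ through $z$ and $z'$. Both $\Theta\circ s$ and
$\Theta\circ s'$ are local inverses of $\rho$ through the same point, so
they coincide. Thus $z$ and $z'$ represent the same determination of
$(u,v)$, that is, $z=z'$. So $\Theta$ is an open embedding, and $Z$ has
genus at most one by Proposition~\ref{prop:genus}.

\emph{A product structure.}
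Let $\Pi_i$ be the kernel of the action of $\Pi$ on $F_i$. These subgroups
are normal. Let $Y_1$, $Y_2$ and $Y$ be the connected coverings of
$X^\circ$ with fibres $F/\Pi_1$, $F/\Pi_2$ and $F/\Pi_1\Pi_2$. The group
$\Pi_1$ moves only second coordinates, and $\Pi_2$ only first coordinates.
The $\Pi_1\Pi_2$-orbit of $(x,y)\in F$ is therefore the full product
$\Pi_2x\times\Pi_1y$. Within it, each $\Pi_1$-orbit meets each
$\Pi_2$-orbit exactly once. Consequently
\begin{equation}\label{eq:fibre}
 Z=Y_1\times_YY_2 .
\end{equation}

By (i), loops in $W\cap X^\circ$, joined to the base point in any way,
belong to $\Pi_1$. So $Y_1$ and $Y$ are trivial over $W\cap X^\circ$.
Moreover, points of $F$ with distinct second coordinates have distinct
images in $F/\Pi_2$. Hence there is a sheet $W'\subset Y$ over
$W\cap X^\circ$ above which $Y_1\to Y$ is trivial and $Y_2\to Y$ has a
connected component $V$ of degree at least five. In the same way, (ii)
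gives a sheet $\Delta'\subset Y$ over $\Delta\setminus\{a\}$ above which
$Y_2\to Y$ is trivial and $Y_1\to Y$ is not.

\emph{The lower bound.}
The closures of $W'$ and $\Delta'$ in $Y$ are disjoint closed discs with
finitely many punctures. Since $Y$ is connected, we can join their
boundaries by an embedded band $B$ that is otherwise disjoint from them.
Put $Q=\overline{W'}\cup B\cup\overline{\Delta'}$. Over $Q$, the monodromy of
$Y_1\to Y$ depends only on the winding number about the puncture of
$\Delta'$. It is generated by one permutation $\sigma\ne\id$.

The covering $Y_2\to Y$ is trivial over $B\cup\overline{\Delta'}$. So at
least five disjoint copies of this set are attached to $\partial V$. Since
$V$ is connected, five of the attaching arcs can be joined by an embedded
tree in $\overline V$. A thin neighbourhood of the tree, together with the
five copies, is a disc with five punctures $Q_2\subset Y_2$, lying over
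$Q$. By \eqref{eq:fibre}, the covering $Z\to Y_2$ is the pullback of
$Y_1\to Y$. Hence a positive loop about any of the five punctures of $Q_2$
acts by the same permutation $\sigma$.

Choose a cycle of $\sigma$ of length $\ell$, where $2\le\ell\le\infty$, and
identify the interior of $Q_2$ topologically with $\C\setminus\{x^5=1\}$.
The cycle defines an open subset of $Z$ homeomorphic to
\begin{equation*}
 \{x^5=1+y^\ell,\ y\ne0\}\quad(\ell<\infty),
 \qquad\text{or}\qquad \{x^5=1+e^y\}\quad(\ell=\infty).
\end{equation*}
By the Riemann--Hurwitz formula, the first surface has genus
$\frac12\bigl(4\ell-3-\gcd(5,\ell)\bigr)\ge2$. The second is a five-sheeted
cover of the $y$-plane with infinitely many points of total ramification,
so its genus is infinite. This contradicts the upper bound.
\end{proof}

\subsection{A common approach to the invariant set}
For $H=\{\id\}$ and $K=\{0\}$, the following statement is the classical fact
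that postsingular points accumulate at a nonlinearizable indifferent point.
We need it for all members of $H$ simultaneously.

\begin{proposition}\label{prop:orbits}
There exist $N$, points $w_h\in S_N$ for $h\in H$, integers $j_k\to\infty$,
and points $z_k\notin K$ tending to $K$, such that
\begin{equation}\label{eq:orbits}
 h(z_k)=\iter f{j_k}(w_h)\qquad\text{for all $h\in H$ and all $k$}.
\end{equation}
\end{proposition}
\begin{proof}
We claim that the forward $G$-orbit of $\Sigma$ meets
$\iota(U\setminus K)$ for every round neighbourhood $U\subset U_0$. Suppose
that it does not, and shrink $U$ so that it is relatively compact in $U_0$.
We construct holomorphic maps $s_n:U\to X$ that equal
$\iota\circ\iter f{-n}$ near $K$ and satisfy $\iter Gn\circ s_n=\iota$,
beginning with $s_0=\iota$.

Given $s_n$, the assumption shows that $s_n(U)$ avoids $\Sigma$. The tuple
$u\circ s_n$ is holomorphic near $K$ and continues along paths in the
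complement of the discrete set $s_n^{-1}(\Sigma_1)$. The fundamental group
of this complement is generated by loops close to $K$ and by conjugates of
small loops about the punctures outside $K$. The former fix the initial
determination. The latter fix every determination, by the definition of
$\Sigma$. So $u\circ s_n$ is single-valued. By Lemma~\ref{lem:removable} it
extends to $U$, with all coordinates outside $E(f)$. Its lift $s_{n+1}$
equals $\iota\circ\iter f{-n-1}$ near $K$ and satisfies
$G\circ s_{n+1}=s_n$. This completes the induction. The maps
$\phi_{\id}\circ s_n$ now contradict Lemma~\ref{lem:unstable}(b), and the
claim follows.

Thus there are $a_k\in\Sigma$, $j_k\ge0$ and $z_k\notin K$ tending to $K$
with $\iter G{j_k}(a_k)=\iota(z_k)$. By Proposition~\ref{prop:common}, the
tuples $(\phi_h(a_k))_{h\in H}$ belong to a finite set $S_N^H$. Pass to a
subsequence on which they equal one tuple $(w_h)$. Applying $\phi_h$ gives
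\eqref{eq:orbits}. Each value of $j_k$ occurs only finitely often, because
$z_k=\iter f{j_k}(w_{\id})$ tends to $K$ from outside. So $j_k\to\infty$.
\end{proof}

\section{The main theorems and their consequences}\label{sec:conclude}

\subsection{The index bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Normalize $z_0=0$. Let $H\ni\id$ be a finite set of representatives of
distinct cosets of $\cyc{\iter fp}$, and apply
Proposition~\ref{prop:orbits} to the finite type map $\iter fp$. Each $w_h$
lies on the forward $f$-orbit of some $v_h\in S(f)$, and
$h(z_k)=\iter f{pj_k}(w_h)$. So $v_h$ is active at $\{0\}$.

Suppose that $v_h$ and $v_{h'}$ are equivalent. Then
$\iter fr(w_h)=\iter fs(w_{h'})$ for some $r,s\ge0$, whence
\begin{equation*}
 \iter fr(h(z_k))=\iter fs(h'(z_k))\qquad\text{for all }k.
\end{equation*}
By the identity theorem, $\iter fr\circ h=\iter fs\circ h'$ near $0$.
Evaluation at $0$ gives $r\equiv s\pmod p$. After adding the same integer to
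$r$ and $s$, both are multiples of $p$. So $h$ and $h'$ lie in the same
coset, and $h=h'$. Therefore $\#H\le\nu(f,\{0\})$.
\end{proof}

\begin{corollary}\label{cor:families}
For $z^d+c$ with $d\ge2$, for $\lambda e^z$ and for $\lambda ze^z$, the
return map at every nonlinearizable indifferent periodic point has trivial
centraliser. If $|\lambda|=1$ and $f=\lambda\sin z$ or $f=\lambda\tan z$ is
not linearizable at $0$, then $\Cent(f)=\{\pm\iter fk:k\in\Z\}$.
\end{corollary}
\begin{proof}
In the first three families, at most one singular value has an infinite
orbit. In the last two, at most two do. There $-\id$ commutes with $f$ and
is not an iterate, since $f$ has infinite order.
\end{proof}

\subsection{Rational maps and polynomials}

\begin{proof}[Proof of Theorem~\ref{thm:rational}]
Write $C=\Cent(f)$, and let $L$ be the field generated over $\C$ by the
germs in $C$. By Proposition~\ref{prop:sphere}, for every finite
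$H\subset C$ containing $\id$, the subfield $\C(H)$ is identified through
$\iota$ with the function field of $X_H\simeq\Chat$.

\emph{The degree homomorphism.} For $h\in C$, choose such a set $H$
containing $h$ and put
\begin{equation*}
 \delta(h)=\frac{[\C(H):\C(h)]}{[\C(H):\C(z)]}
          =\frac{\deg\phi_h}{\deg\phi_{\id}} .
\end{equation*}
By multiplicativity of degrees, this does not depend on $H$. Precomposition
with $h'\in C$ is an automorphism of $L$ taking $\C(z)$ to $\C(h')$ and
$\C(h)$ to $\C(h\circ h')$. So $\delta:C\to\R_{>0}$ is a homomorphism, and
$\delta(f)=d$. By Theorem~\ref{thm:main}, $\cyc f$ has finite index in $C$.
It follows that $\delta(C)=\{e^k:k\in\Z\}$ for some real number $e>1$, that
$d=e^m$ for an integer $m\ge1$, and that $T=\ker\delta$ has finite order
$n$. The index is $nm$. Choose $\gamma\in C$ with $\delta(\gamma)=e$.

\emph{The model.} Take for $H$ the finite set $\{h\in C:1\le\delta(h)<d\}$.
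Every $h\in C$ with $\delta(h)\ge1$ equals $\iter fk\circ h'$ with $k\ge0$
and $h'\in H$, and so belongs to $\C(H)$. Therefore precomposition with
such an $h$ maps $\C(H)$ into itself. It defines a rational self-map
$\hat h$ of $X_H$, with $\hat h\circ\iota=\iota\circ h$ and
$\deg\hat h=\delta(h)$. In particular $e$ is an integer.

The group $T$ acts faithfully by M\"obius maps fixing $\iota(0)$. In a
suitable coordinate $w$ with $w(\iota(0))=0$, it is the group of rotations
$w\mapsto\zeta w$, $\zeta^n=1$. The commutator of $\gamma$ with an element
of $T$ lies in $T$ and has multiplier one, so it is the identity. Hence
$g=\hat\gamma$ commutes with these rotations, and $g(w)=wR(w^n)$ with
$R(0)\ne0,\infty$. Put $\varphi=\phi_{\id}$, whose local inverse is $\iota$.
Then \eqref{eq:structure} holds, and $\hat f=\omega\,\iter gm$ with
$\omega^n=1$.

Write $R=R_1/R_2$ in lowest terms. It is nonconstant because $e\ge2$, and
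\begin{equation}\label{eq:degree}
 e=\max\{1+n\deg R_1,\ n\deg R_2\}\ge n .
\end{equation}
Thus $nm\le em\le e^m=d$.

\emph{Polynomials.} Suppose that $f$ is a polynomial. By
\eqref{eq:diagram}, each set $\phi_h^{-1}(\infty)$ is finite and totally
invariant under $G=\hat f$. Since $G$ has an indifferent fixed point, it is
not conjugate to $w^{\pm d}$, and so it has at most one exceptional point.
Placing this point at infinity makes $G$ and all the $\phi_h$ polynomials.

Let $\beta_f$ and $\beta_G$ be B\"ottcher coordinates at infinity. The germ
$\beta_f\circ\phi_h\circ\beta_G^{-1}$ commutes with $w^d$, so it is a
monomial. Indeed, if it equals $cw^ke^{\xi(w)}$ with $\xi(\infty)=0$, then
$\xi(w^d)=d\,\xi(w)$, which forces $\xi=0$. Hence
\begin{equation*}
 \beta_f\circ\phi_h=c_h\,\beta_G^{\,\delta(h)\deg\varphi}\qquad(h\in H).
\end{equation*}
Each $\delta(h)$ here is an integer. So near infinity, $\pi$ is invariant
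under a rotation of order $\deg\varphi$ in the coordinate $\beta_G$. Since
$\pi$ is locally injective, $\deg\varphi=1$. Using $\varphi$ as the
coordinate on $X_H$, we see that every $h\in C$ with $\delta(h)\ge1$ is a
polynomial. In particular, $T$ consists of rotations about $0$ and $g$ is a
polynomial. Now \eqref{eq:degree} gives $n\le e-1$, so
$nm\le(e-1)m\le e^m-1=d-1$.

\emph{Sharpness.} The maps
\begin{equation*}
 \frac{\lambda z}{1+z^d}\qquad\text{and}\qquad\lambda z+z^d
\end{equation*}
commute with rotations of order $d$ and $d-1$ respectively. They are not
linearizable when $\lambda$ is a root of unity, nor for generic
$\lambda\in\T$, by Cremer's theorem~\cite[\S11]{Milnor}. For these
parameters both bounds are equalities.
\end{proof}

The polynomial $\lambda z+z^d$ has $d-1$ finite critical values. So it also
shows that \eqref{eq:main} is sharp for every positive value of $\nu$.

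\begin{proof}[Proof of Corollary~\ref{cor:dichotomy}]
If $\alpha\in\Bcal$, then $f$ is conjugate to an irrational rotation.
Comparison of coefficients shows that only dilations commute with such a
rotation. If $\alpha\notin\Bcal$, then $f$ is not linearizable
by~\cite{DLZ}, and Theorem~\ref{thm:rational} applies. If $n>1$, then $f$ has
a rotational symmetry. If $n=1$ and $m>1$, then $f=\iter gm$ is a proper
iterate. Conversely, a nontrivial rotational symmetry or a proper iterative
root belongs to $\Cent(f)\setminus\cyc f$.
\end{proof}

For general rational maps, the factor $\varphi$ cannot be removed.

\begin{example}[A symmetry that is not rational]\label{ex:algebraic}
Choose $\lambda\in\T\setminus\{\pm1\}$ so that
\begin{equation*}
 G(w)=w\,\frac{w^3+\lambda}{1+\lambda w^3}
\end{equation*}
is not linearizable at $0$. Since $G(1/w)=1/G(w)$, there is a rational map
$f$ of degree four with $f\circ\varphi=\varphi\circ G$, where
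$\varphi(w)=w/(1+w^2)$. If $\zeta=e^{2\pi i/3}$, the germ
$h=\varphi\circ(\zeta\varphi^{-1})$ has order three and commutes with $f$. It
is not rational. Otherwise $\varphi(\zeta w)=h(\varphi(w))$ would be
invariant under $w\mapsto1/w$, whereas its set of poles is not.
\end{example}

\subsection{Circle diffeomorphisms}

\begin{proof}[Proof of Theorem~\ref{thm:circle}]
Proposition~\ref{prop:orbits} holds for $K=\T$, and the points $z_k$
accumulate at a point of $\T$. The proof of Theorem~\ref{thm:main}, with
$p=1$, therefore gives the index bound.

In the coordinate $z=e^{2\pi ix}$, the Arnold map is
\begin{equation*}
 f(z)=e^{2\pi ia}z\exp\bigl(\pi b(z-1/z)\bigr),\qquad E(f)=\{0,\infty\}.
\end{equation*}
It commutes with $\tau$ and has two critical points, which $\tau$ exchanges.
It has no asymptotic value in $\C^*$. Indeed, if $f$ had such a limit along
a path to infinity, then $\operatorname{Re}z\to-\infty$ along the path. So
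$\arg z$ would be bounded, and $\log z+\pi bz$ could not converge. The end
at $0$ is symmetric. Thus $S(f)\subset\{0,\infty,v,\tau(v)\}$, where $v$ is a
critical value.

Suppose that $f$ is not linearizable and that
$h\in\Cent(f,\T)\setminus\cyc f$. Apply Proposition~\ref{prop:orbits} to
$H=\{\id,h\}$. As in the proof of Theorem~\ref{thm:main}, the points
$w_{\id}$ and $w_h$ lie on the orbits of inequivalent active singular
values. These must be $v$ and $\tau(v)$, in some order. So
$\iter fr(w_h)=\tau(\iter fs(w_{\id}))$ for some $r,s\ge0$, and
\eqref{eq:orbits} gives
\begin{equation*}
 \iter fr(h(z_k))=\tau\bigl(\iter fs(z_k)\bigr)\qquad\text{for all }k.
\end{equation*}
Near $\T$, the maps $\iter fr\circ h$ and $\iter fs$ preserve each side of
the circle, while $\tau$ exchanges the sides. Since $z_k\notin\T$, this is a
contradiction. Conversely, a linearizable diffeomorphism has an uncountable
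centraliser.
\end{proof}

\subsection{Entire functions}
We use a theorem of Bergweiler--Hinkkanen~\cite[Theorem~3]{BH}. In the form
we need, it says that if $f$ and $G$ are entire and neither is a polynomial
of degree at most one, then only countably many entire functions $\phi$
satisfy $\phi\circ G=f\circ\phi$.

\begin{proof}[Proof of Theorem~\ref{thm:entire}]
If $\Cent(f)$ is uncountable, it has an uncountable subset $H\ni\id$ whose
members are holomorphic on one disc $U_0$. Construct $X_H$ using the
$\C$-valued version of Lemma~\ref{lem:lift}. Since $f$ is entire, $G$ is
defined on all of $X_H$, and \eqref{eq:diagram} holds. The Schwarz--Pick
lemma and Lemma~\ref{lem:unstable}(a) show that $X_H$ is not hyperbolic. It
is not compact, because $\phi_{\id}$ is a nonconstant holomorphic function.
So it is $\C$ or $\C^*$.

Lift $G$ to an entire function $\widetilde G$ on the universal cover, fixing
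a point above $\iota(0)$. Its germ there is conjugate to $f$, so neither
$\widetilde G$ nor $f$ is affine. The functions $\phi_h$ lift to
uncountably many distinct entire solutions of
$\phi\circ\widetilde G=f\circ\phi$. This contradicts~\cite{BH}.
\end{proof}

\begin{remark}[Scope of the results]
The exclusion of M\"obius maps in Theorem~\ref{thm:main} is necessary, since
$z/(1+z)$ is nonlinearizable and embeds in a flow. We do not know whether
$\cyc f$ has finite index in $\Cent(f)$ at every Cremer point of a
meromorphic function with infinitely many singular values.
Proposition~\ref{prop:genus} remains valid for such functions, but
Section~\ref{sec:monodromy} uses the finiteness of $S(f)$, both to define
the monodromy and to extract the sequence in \eqref{eq:orbits}. In that
generality we have proved only the countability statement of
Theorem~\ref{thm:entire}, and only for entire functions.
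\end{remark}

\end{document}
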